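\documentclass[a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem*{question}{Question}
\newtheorem*{note}{Note}

\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\Mmod}{\mathcal{M}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\Ash}{A^{\natural}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Lie}{Lie}
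\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cc}{cc}

\begin{document}

\title[The rank of the Fourier-Mukai transform]
{The rank of the Fourier-Mukai transform of a holonomic $\Dmod$-module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Abelian variety, holonomic D-module, perverse sheaf, Fourier-Mukai
transform, Euler characteristic, Gauss map}

\begin{abstract}
The Fourier-Mukai transform of a holonomic $\Dmod$-module on a complex abelian
variety is generically a vector bundle, of rank equal to the Euler characteristic. We
bound this rank from below in terms of the way the characteristic variety is fibered
by abelian subvarieties. On any simple abelian variety of dimension $g$, a holonomic
module whose support has dimension $0<d<g$ has Euler characteristic at least
$(g/4d)^d$, and this is optimal apart from the value of the constant $4$. The support
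may have arbitrary singularities, and the same bounds hold for perverse sheaves with
coefficients in any field.
\end{abstract}
\maketitle

\section{Overview of the paper}

\subsection{Introduction}

Let $A$ be a complex abelian variety of dimension $g$, and let $\Ash$ be the moduli
space of flat line bundles on $A$. The Fourier-Mukai transform $\FM_A$ of Laumon
\cite{Lau} and Rothstein \cite{Rot} turns coherent $\Dmod_A$-modules into complexes
of coherent sheaves on $\Ash$. Schnell \cite{S1,S2} asked what the transform of a
\emph{holonomic} module $\Mmod$ looks like. He proved that, away from finitely many
proper linear subvarieties, it is a vector bundle placed in degree zero. Its rank is
therefore the Euler characteristic
\[
  \chi(A,\Mmod)=\sum_{k}(-1)^k\dim \mathbf{H}^k\bigl(A,\DR_A(\Mmod)\bigr).
\]
The same number is the dimension of the representation attached to $\Mmod$ by the
Tannakian formalism for convolution \cite{KW,Kr}.

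The smallest value of the rank is well understood: a simple module of rank zero is,
up to a twist, pulled back from a proper quotient of $A$ \cite{S1,W2}. One would like
a quantitative form of this fact.

\begin{question}
How small can the rank of $\FM_A(\Mmod)$ be? Does a small rank force the support of
$\Mmod$ to be fibered over a quotient of $A$?
\end{question}

Products of curves suggest an answer. A product of curves of genera $g_1,\dotsc,g_d$,
embedded in the product of their Jacobians, carries a module of rank $\prod(2g_i-2)$.
We attach to every subvariety of dimension $d$ a sequence of slopes that play the
role of the genera. Our main theorem says that, for subvarieties with finite
stabilizer, the rank is at least $4^{-d}$ times the product of these slopes.

\begin{note}
Here is how this relates to earlier work.
\begin{enumerate}
\item The inequality $\chi\geq 0$ is due to Franecki and Kapranov \cite{FK}, whose
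formula for $\chi$ is our starting point. Generic vanishing for perverse sheaves is
proved in \cite{KW,S1}, and over any field in \cite{BSS}.
\item For a smooth $d$-fold of maximal Albanese dimension and irregularity $q$ without
irregular fibrations, Pareschi and Popa \cite{PP} proved that $\chi(\omega)\geq q-d$;
see also \cite{LP}. Like the inequality of Castelnuovo and de Franchis that it
generalizes, this bound is linear in $q$.
\item For \emph{smooth} subvarieties with ample normal bundle, the signed Euler
characteristic is at least $\max\bigl(g,2^{\min(d,\lfloor\sqrt{g-1}\rfloor)}\bigr)$
\cite{JKLM}. For fixed $d$ this is again linear in $g$, whereas our bound has order
$g^d$.
\item On \emph{very general} abelian varieties one can use deformation theory, as
Pirola did for curves \cite{Pir}. We make no assumption about the moduli of $A$.
\end{enumerate}
\end{note}

We do not characterize the image of the Fourier-Mukai transform. Nor do we find the
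best constant, and on a simple abelian variety the bound is only useful for $d$ below
about $g/4$. In particular, it says nothing about divisors when $g$ is large.

\subsection{Results about perverse sheaves}
\label{subsec:results-c}

We state the results first for perverse sheaves, with coefficients in an arbitrary
field. They are proved in \S\ref{subsec:proofs}. If $X$ is an irreducible component
of the support of a perverse sheaf $E$, then $E[-\dim X]$ is a local system on a dense
open subset of $X$. We call its rank the \emph{rank of $E$ along $X$}.

\begin{theorem}\label{thm:c-simple}
Let $E$ be a perverse sheaf on a simple abelian variety $A$ of dimension $g$. Suppose
that the support of $E$ has an irreducible component of dimension $d$, with $0<d<g$,
along which $E$ has rank $r$. Then
\[
  \chi(A,E)\;\geq\; r\binom{2d}{d}^{-1}\Bigl(\frac gd\Bigr)^d
  \;>\; r\Bigl(\frac{g}{4d}\Bigr)^d .
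\]
\end{theorem}

For all $0<d<g$ there are examples with $r=1$ and $\chi(A,E)\leq(2eg/d)^d$; see
\S\ref{subsec:examples}.

In general, one has to take abelian subvarieties into account. Let $X\subseteq A$ be
an irreducible closed subvariety of dimension $d\geq1$. For an abelian subvariety
$B\subseteq A$, let $\rho_X(B)$ be the dimension of the general fiber of the morphism
from $X$ to its image in $A/B$.

\begin{definition}\label{def:slope}
The \emph{slope} of $X$ is the rational number
\[
  \mu(X)=\min\Bigl\{\frac{\dim B}{\rho_X(B)}\ \Big\vert\
    \text{$B\subseteq A$ an abelian subvariety with $\rho_X(B)>0$}\Bigr\}.
\]
A \emph{slope filtration} for $X$ is a chain of abelian subvarieties
$0=B_0\subset B_1\subset\dotsb\subset B_n$ with the following property: if $X_i$ is
the image of $X$ in $A/B_i$, then $B_i/B_{i-1}$ achieves the minimum in the definition
of $\mu(X_{i-1})$, and $X_n$ is a point. We put
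\[
  \mu_i=\mu(X_{i-1}),\qquad d_i=\dim X_{i-1}-\dim X_i,\qquad
  \Pi(X)=\mu_1^{d_1}\dotsm\mu_n^{d_n}.
\]
\end{definition}

Slope filtrations exist by induction on $d$, and our results hold for every choice of
one. Testing $\mu(X_{i-1})$ against $B_{i+1}/B_{i-1}$ shows that $\mu_i\leq\mu_{i+1}$,
and so
\begin{equation}\label{eq:Pi-mu}
  \Pi(X)\geq\mu(X)^d.
\end{equation}
One always has $\mu(X)\geq1$, with equality exactly when $X$ is invariant under a
nonzero abelian subvariety. If $A$ is simple, then $\Pi(X)=(g/d)^d$.

\begin{theorem}\label{thm:c-general}
Let $E$ be a perverse sheaf on an abelian variety $A$. Let $X$ be an irreducible
component of its support, of dimension $d\geq1$ and with finite stabilizer, along which
$E$ has rank $r$. Then
\[
  \chi(A,E)\geq r\binom{2d}{d}^{-1}\Pi(X).
\]
\end{theorem}

\subsection{Results about holonomic modules}
\label{subsec:results-h}

The bound actually applies to every component of the characteristic variety. Let
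$\Mmod$ be a holonomic $\Dmod_A$-module, regular or not. Its characteristic cycle is a
finite sum
\[
  \cc(\Mmod)=\sum_X m_X\Lambda_X,\qquad m_X\geq0,
\]
where $X$ runs over irreducible closed subvarieties of $A$, and $\Lambda_X\subseteq
T^{\ast}A$ is the closure of the conormal bundle of the smooth locus of $X$. We say
that $X$ \emph{occurs in} $\Mmod$ if $m_X>0$. Every irreducible component of the
support occurs.

\begin{theorem}\label{thm:h-main}
For every holonomic $\Dmod_A$-module $\Mmod$, the generic rank of $\FM_A(\Mmod)$
satisfies
\[
  \chi(A,\Mmod)\geq\sum_X m_X\binom{2\dim X}{\dim X}^{-1}\Pi(X),
\]
the sum being over all $X$ of positive dimension with finite stabilizer.
\end{theorem}

Read in the other direction, this is the structure theorem that was asked for above.
For $\chi(A,\Mmod)=0$, it gives back the invariance under an abelian subvariety.

\begin{corollary}\label{cor:structure}
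If a subvariety $X$ of dimension $d\geq1$ occurs in $\Mmod$, then there is a nonzero
abelian subvariety $B\subseteq A$ such that
\[
  \dim B\leq\max\bigl(1,\,4\chi(A,\Mmod)^{1/d}\bigr)\cdot\rho_X(B).
\]
\end{corollary}

On a simple abelian variety, we get a gap in the dimensions that can occur.

\begin{corollary}\label{cor:gap}
Let $A$ be simple, and let a subvariety of dimension $d\geq1$ occur in $\Mmod$.
\begin{enumerate}[label=(\alph*)]
\item Either $d<\log_2\chi(A,\Mmod)$, or $d>g/8$.
\item If $g\geq32$ and $\chi(A,\Mmod)\leq g^2/64$, then either $d=1$, or $d>g/8$.
\end{enumerate}
\end{corollary}

We now outline the proof. Put $V=H^0(A,\Omega_A^1)$, so that $T^{\ast}A=A\times V$.
The \emph{Gauss degree} $\delta(X)$ is the number of points in a general fiber of
$\Lambda_X\to V$. In other words, it counts the zeros of a general one-form on the
smooth locus of $X$. The Euler characteristic is a sum of Gauss degrees, so the
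problem is to bound $\delta(X)$ from below.

The difficulty is that $\delta(X)$ need not be the Euler characteristic of the
intersection complex of $X$, or of a resolution, since both receive contributions from
the singular locus. We compare it instead with the number
\[
  p(X)=\text{rank of the restriction map }
  \textstyle\bigwedge^dV\to H^0\bigl(X_{\mathrm{reg}},\Omega^d_{X_{\mathrm{reg}}}\bigr).
\]
Theorem~\ref{thm:h-main} follows from an upper and a lower bound for this number.

\begin{theorem}\label{thm:upper}
If $X$ has dimension $d\geq1$ and finite stabilizer, then
$p(X)\leq\binom{2d}{d}\delta(X)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every irreducible $X\subseteq A$ of positive dimension, $p(X)\geq\Pi(X)$.
\end{theorem}

Suppose that a general one-form $\xi$ had too few zeros for Theorem~\ref{thm:upper} to
hold. Then some nonzero $d$-form would vanish to order $d+1$ at all of them. On a
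suitable birational model, this produces an exact subcomplex of
$(\Omega^{\bullet},\xi\wedge)$ whose last term is a big line bundle, and a vanishing
theorem of Esnault and Viehweg rules that out. The use of this complex goes back to
Green and Lazarsfeld \cite{GL}, and for surfaces the conclusion is closely related to
Bogomolov's inequality $c_1^2\leq4c_2$ \cite{Bog}.

For Theorem~\ref{thm:lower}, we view $p(X)$ as the rank of the hermitian form on
$\bigwedge^dV$ given by integration over $X$. After normalizing the metric on $V$ in
the manner of Kempf and Ness \cite{KN}, we use the Khovanskii-Teissier inequalities to
show that the form is small on every decomposable vector. Being an average of
projections onto decomposable vectors, it must then have large rank. The device of
normalizing a matrix and then comparing its trace with its Hilbert-Schmidt norm is
borrowed from complexity theory \cite{For,BDWY}.

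\section{The Fourier-Mukai transform and Gauss maps}

\subsection{The rank as a sum of Gauss degrees}
\label{subsec:index}

We recall the known facts that reduce everything to a statement about one subvariety.
By Kashiwara's index theorem \cite{Kas}, $\chi(A,\Mmod)$ is the intersection number of
$\cc(\Mmod)$ with the zero section of $T^{\ast}A$. Moving the zero section to
$A\times\{\xi\}$, for general $\xi\in V$, gives the formula of Franecki and Kapranov
\cite{FK}:
\begin{equation}\label{eq:FK}
  \chi(A,\Mmod)=\sum_X m_X\,\delta(X).
\end{equation}

A perverse sheaf $E$ with coefficients in any field also has a characteristic cycle
$\sum m_X\Lambda_X$, for which the index theorem holds \cite[Chapter~IX]{KS}. Hence
$\chi(A,E)$ is given by the same formula. The $m_X$ are nonnegative, because the
microlocal stalks of a perverse sheaf lie in a single degree
\cite[Theorem~10.3.12]{KS}. If $X$ is an irreducible component of the support, then
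$m_X$ is the rank of $E$ along $X$.

\subsection{The Nash bundle}
\label{subsec:Nash}

From now on, $X\subseteq A$ is an irreducible closed subvariety of dimension $d\geq1$.
We regard its tangent spaces as subspaces of $\Lie A=V^{\ast}$. For a linear subspace
$U\subseteq\Lie A$, define
\[
  \rho_X(U)=\min\bigl\{\dim(T_xX\cap U)\ \big\vert\ x\in X_{\mathrm{reg}}\bigr\}.
\]
The minimum is achieved on a dense Zariski-open subset, and $\rho_X(\Lie B)=\rho_X(B)$
by generic smoothness. We call $x\in X_{\mathrm{reg}}$ \emph{very general} if
$\dim(T_xX\cap\Lie B)=\rho_X(B)$ for every abelian subvariety $B$. There are only
countably many $B$, so every nonempty open subset of $X$ contains very general points.

Let $\gamma$ be the map that sends $x\in X_{\mathrm{reg}}$ to the quotient $V\to
T_x^{\ast}X$, viewed as a point of a Grassmannian. Choose a projective resolution of
singularities $Y\to X$ on which $\gamma$ becomes a morphism, and let
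\[
  V\tensor\shO_Y\to\shE
\]
be the pullback of the universal quotient bundle. It is locally free of rank $d$.

\begin{lemma}\label{lem:Nash}
The bundle $\shE$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Pullback of one-forms induces an injection $\shE\hookrightarrow\Omega_Y^1$, and
$p(X)\leq h^0(Y,\det\shE)$.
\item A general $\xi\in V$, viewed as a section of $\shE$, vanishes along a reduced
scheme consisting of $\delta(X)$ points.
\item If $X$ has finite stabilizer, then $\det\shE$ is big.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathscr{K}$ be the kernel of $V\tensor\shO_Y\to\shE$. Over a dense open subset,
it is also the kernel of $V\tensor\shO_Y\to\Omega_Y^1$. Since $\Omega_Y^1$ and $\shE$
are torsion-free, we get the injection in (a). The restriction of $d$-forms therefore
factors through $H^0(Y,\det\shE)$.

The total space of $\mathscr{K}$ is smooth and irreducible of dimension $g$, and
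birational to $\Lambda_X$ over $V$. Its fiber over $\xi\in V$ is the zero scheme of
$\xi$, so (b) follows from generic smoothness.

For (c), it is enough to show that $\gamma$ is generically finite. If it is not, take
a very general point $x$ and an irreducible curve $S\subseteq X_{\mathrm{reg}}$
through $x$ on which $\gamma$ is constant. Let $B\neq0$ be the abelian subvariety
generated by $S-x$. It is dominated by a sum of copies of $S-x$, so $\Lie B$ is
spanned by tangent vectors to $S$. All of these lie in $T_xX$. Hence
$\rho_X(B)=\dim B$, which means that $B$ stabilizes $X$.
\end{proof}

\section{Results about zeros of one-forms}

\subsection{Exact subcomplexes}

The purpose of this section is to prove a restriction on exact subcomplexes of
$(\Omega^{\bullet},\xi\wedge)$. We need the following vanishing theorem
\cite[\S3 and \S6]{EV}.

\begin{theorem}[Esnault-Viehweg]\label{thm:EV}
Let $Y$ be a smooth projective variety of dimension $d$, and let $\shL$ be a line
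bundle with $\shL^m\simeq\shO_Y(G)$. Suppose that $G$ is an effective divisor with
simple normal crossing support, that all its multiplicities are less than $m$, and
that its complement is affine. Then
\[
  H^q\bigl(Y,\Omega_Y^p(\log G)\tensor\shL^{-1}\bigr)=0\qquad\text{for $p+q\neq d$.}
\]
\end{theorem}

\begin{proposition}\label{prop:exact}
Let $Y$ be a smooth projective variety of dimension $d\geq1$, and let
$\xi\in H^0(Y,\Omega_Y^1)$. Let $K^{\bullet}$ be an exact complex of locally free
sheaves in degrees $0,\dotsc,d$, such that $K^d$ is a line bundle. Suppose that there
is a morphism of complexes $K^{\bullet}\to(\Omega_Y^{\bullet},\xi\wedge)$ that is
nonzero in degree $d$. Then $K^d$ is not big.
\end{proposition}

\begin{proof}
Suppose that $K^d$ is big. A bounded exact complex of locally free sheaves remains
exact after pullback, so we may replace $Y$ by any higher smooth projective birational
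model. By Kodaira's lemma and resolution of singularities, we can thus assume that
\[
  K^d\sim_{\QQ}H+D,
\]
where $H$ is an ample $\QQ$-divisor, and $D$ is an effective $\QQ$-divisor with simple
normal crossing support. Put $\shL=K^d\tensor\shO_Y(-\lfloor D\rfloor)$. Take $m\geq2$
sufficiently divisible, take a general divisor $H'\in|mH|$, and set
\[
  G=H'+m\bigl(D-\lfloor D\rfloor\bigr).
\]
Then $\shL^m\simeq\shO_Y(G)$. The complement of $G$ is the complement of a Cartier
divisor in the affine variety $Y\setminus H'$, hence affine. So Theorem~\ref{thm:EV}
applies.

Consider the complex $C^{\bullet}=\Omega_Y^{\bullet}(\log G)\tensor\shL^{-1}$ with
differential $\xi\wedge$. The morphism $K^{\bullet}\tensor\shL^{-1}\to C^{\bullet}$
gives a commutative square
\[
\begin{array}{ccc}
  H^0\bigl(Y,K^d\tensor\shL^{-1}\bigr) & \longrightarrow & H^0(Y,C^d)\\[2pt]
  \big\downarrow && \big\downarrow\\[2pt]
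  \mathbf{H}^d\bigl(Y,K^{\bullet}\tensor\shL^{-1}\bigr) & \longrightarrow &
  \mathbf{H}^d(Y,C^{\bullet}).
\end{array}
\]
The top arrow is injective, since it comes from a nonzero morphism of line bundles.
The kernel of the right arrow is a quotient of the $(d-1)$-st hypercohomology group of
$[C^0\to\dotsb\to C^{d-1}]$. That group is zero, because $H^q(Y,C^p)=0$ for $p+q=d-1$.
The bottom left group is zero because $K^{\bullet}$ is exact. It follows that the top
left group is zero. This is absurd, since
$K^d\tensor\shL^{-1}=\shO_Y(\lfloor D\rfloor)$ has a nonzero section.
\end{proof}

\subsection{The upper bound}

We apply this to the Koszul complex of the Nash bundle. The point of using $\shE$
instead of $\Omega_Y^1$ is that a general one-form has no zeros as a section of $\shE$
other than those counted by $\delta(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\xi\in V$ be general, and let $Z\subseteq Y$ be its zero scheme as a section of
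$\shE$. By Lemma~\ref{lem:Nash}, $Z$ consists of $\delta(X)$ reduced points, and
$L=\det\shE$ is big. Let $\pi\colon Y'\to Y$ be the blowup of $Z$, with exceptional
divisor $F$.

Near a point of $Z$, the components of $\xi$ in a local frame of $\shE$ form a system
of coordinates. Thus $\xi$ defines a nowhere vanishing section of
$\pi^{\ast}\shE\tensor\shO_{Y'}(-F)$. Its Koszul complex, with terms
\[
  K^p=\textstyle\bigwedge^p\pi^{\ast}\shE\tensor\shO_{Y'}(-pF),
\]
is exact. The inclusions $K^p\subseteq\pi^{\ast}\Omega_Y^p\subseteq\Omega_{Y'}^p$
commute with $\xi\wedge$. By Proposition~\ref{prop:exact}, the class $\pi^{\ast}L-dF$
is not big.

Now suppose that $p(X)>\binom{2d}{d}\delta(X)$. Vanishing to order $d+1$ at a point of
$Y$ imposes at most $\binom{2d}{d}$ linear conditions, and $h^0(Y,L)\geq p(X)$. Hence
$\pi^{\ast}L-(d+1)F$ is effective. But then
\[
  \pi^{\ast}L-dF=\frac{1}{d+1}\,\pi^{\ast}L
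   +\frac{d}{d+1}\bigl(\pi^{\ast}L-(d+1)F\bigr)
\]
is big, a contradiction.
\end{proof}

\begin{note}
The proof also works when $Z$ is empty. As $p(X)\geq1$, it contains Weissauer's
theorem \cite{W1} that $\delta(X)>0$ whenever $X$ has finite stabilizer.
\end{note}

\section{Results about forms of top degree}

\subsection{Slopes and linear subspaces}

The slope was defined using abelian subvarieties. In this section, we show that it
controls all linear subspaces of $\Lie A$. The tool is Ax's theorem \cite{Ax}, in the
following form.

\begin{theorem}[Ax]\label{thm:Ax}
Let $B$ be a complex abelian variety, and let $S\subseteq\Lie B$ be a connected locally
closed complex submanifold. Suppose that $\exp(S)$ lies in no translate of a proper
abelian subvariety. Then the dimensions of the Zariski closures of $S$ and of
$\exp(S)$ add up to at least $\dim S+\dim B$.
\end{theorem}

\begin{lemma}\label{lem:subspaces}
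For every linear subspace $U\subseteq\Lie A$, one has $\dim U\geq\mu(X)\rho_X(U)$.
\end{lemma}

\begin{proof}
We may assume that $\rho=\rho_X(U)$ is positive. Choose a very general point $x$ in
the open set where $\dim(T_xX\cap U)=\rho$, and translate $X$ so that $x=0$. Use the
exponential map to identify a neighborhood of $x$ in $X$ with a submanifold of
$\Lie A$. The projection of this submanifold to $(\Lie A)/U$ has constant rank. The
connected component through $0$ of its fiber is therefore a submanifold $S\subseteq U$
of dimension $\rho$.

Let $Z\subseteq X$ be the Zariski closure of $\exp(S)$. It is irreducible and contains
$0$, so it generates an abelian subvariety $B$. Since $S$ is connected, it lies in
$U\cap\Lie B$. Put
\[
  u=\dim(U\cap\Lie B)\geq\rho\qquad\text{and}\qquad c=\dim B-u\geq0.
\]
Theorem~\ref{thm:Ax} gives $\dim Z\geq\rho+c$. On the other hand, $Z\subseteq X\cap B$
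passes through the very general point $x$, so
$\dim Z\leq\dim(T_xX\cap\Lie B)=\rho_X(B)$. Therefore
\[
  \mu(X)\leq\frac{\dim B}{\rho_X(B)}\leq\frac{u+c}{\rho+c}\leq\frac{u}{\rho}
  \leq\frac{\dim U}{\rho}.\qedhere
\]
\end{proof}

\subsection{A rank inequality for hermitian operators}

This section is pure linear algebra. Let $V$ be a hermitian vector space of dimension
$g$, let $1\leq d\leq g$, and give $\bigwedge^dV$ the induced inner product. For a
vector $u$, we write $uu^{\ast}$ for the operator $v\mapsto\langle v,u\rangle u$. To a
positive semidefinite operator $H$ on $\bigwedge^dV$, we associate the function
\[
  P_H(h)=\tr\bigl(H\circ\textstyle\bigwedge^dh\bigr)
\]
on the cone of positive semidefinite operators $h$ on $V$. It is a nonnegative
homogeneous polynomial of degree $d$.

\begin{definition}
We call $H$ \emph{admissible} if it satisfies the following two conditions.
\begin{enumerate}[label=(\roman*)]
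\item $H$ is a finite sum of operators $uu^{\ast}$, with $u\in\bigwedge^dV$
decomposable.
\item The function $P_H^{1/d}$ is concave.
\end{enumerate}
\end{definition}

Both conditions are closed. For (i), the reason is that the operators of trace one
satisfying it form the convex hull of a compact set. The group $\SL(V)$ acts on
operators by
\[
  H\cdot a=\textstyle\bigl(\bigwedge^da\bigr)^{\ast}\circ H\circ\bigwedge^da,
\]
and $P_{H\cdot a}(h)=P_H(aha^{\ast})$. This action preserves both conditions.

\begin{proposition}\label{prop:rank}
Let $H$ be admissible, and suppose that the closure of its $\SL(V)$-orbit does not
contain zero. Then $\rk H\geq(g/d)^d$.
\end{proposition}

\begin{proof}
Every element of the orbit closure is admissible, nonzero, and of rank at most
$\rk H$. The trace is a proper function on positive semidefinite operators, so we may
replace $H$ by an element of minimal trace in the orbit closure. We then rescale so
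that $\tr H=1$. Write $P=P_H$.

Minimality says that $P(aa^{\ast})\geq1$ for every $a\in\SL(V)$. By homogeneity,
\[
  P(h)^{1/d}\geq(\det h)^{1/g}
\]
for every positive definite $h$, with equality at $h=\id$. The two sides therefore
have the same differential at $\id$, namely $\frac1g\tr$. A concave function lies
below its tangent plane, and so (ii) gives
\begin{equation}\label{eq:tangent}
  P(h)^{1/d}\leq\frac{\tr h}{g}
\end{equation}
for every positive semidefinite $h$.

Let $u=v_1\wedge\dotsb\wedge v_d$ be a decomposable unit vector, and let $h$ be the
orthogonal projection onto the span of $v_1,\dotsc,v_d$. Then
$\bigwedge^dh=uu^{\ast}$, and \eqref{eq:tangent} becomes
\[
  \langle Hu,u\rangle\leq(d/g)^d.
\]
By (i), we can write $H=\sum c_ju_ju_j^{\ast}$ with decomposable unit vectors $u_j$,
where $c_j\geq0$ and $\sum c_j=1$. Consequently,
\[
  \tr(H^2)=\sum_jc_j\langle Hu_j,u_j\rangle\leq(d/g)^d.
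\]
The Cauchy-Schwarz inequality for the nonzero eigenvalues of $H$ gives
$1=(\tr H)^2\leq\rk H\cdot\tr(H^2)$, and the result follows.
\end{proof}

\subsection{The lower bound}

We first treat the case where the slope is achieved by $A$ itself.

\begin{proposition}\label{prop:semistable}
If $\mu(X)=g/d$, then $p(X)\geq(g/d)^d$.
\end{proposition}

\begin{proof}
Fix any inner product on $V=H^0(A,\Omega_A^1)$, and a projective resolution $Y\to X$.
Give $H^0(Y,\Omega_Y^d)$ the norm
$\|\beta\|^2=\sqrt{-1}^{\,d^2}\int_Y\beta\wedge\bar\beta$. Let
\[
  r\colon\textstyle\bigwedge^dV\to H^0(Y,\Omega_Y^d)
\]
be the pullback map, and put $H=r^{\ast}r$. Then $\rk H=p(X)$. We check the hypotheses
of Proposition~\ref{prop:rank}.

For $x\in X_{\mathrm{reg}}$, let $u_x$ be a unit vector in $\bigwedge^d$ of the
orthogonal complement of $\ker(V\to T_x^{\ast}X)$. It is decomposable, and $H$ is the
integral of $u_xu_x^{\ast}$ against a finite positive measure on $X_{\mathrm{reg}}$.
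Since the operators satisfying (i) form a closed convex cone, $H$ satisfies (i).

Next, write a positive semidefinite operator on $V$ as $h=\sum v_jv_j^{\ast}$, and put
\[
  \omega_h=\sqrt{-1}\sum_j v_j\wedge\bar v_j .
\]
This is a closed semipositive $(1,1)$-form on $A$ that depends linearly on $h$. Let
$v_J$ denote the wedge product of the $v_j$ with $j\in J$. Then
$\bigwedge^dh=\sum_{|J|=d}v_Jv_J^{\ast}$, and so
\[
  P_H(h)=\sum_{|J|=d}\|r(v_J)\|^2=\frac{1}{d!}\int_Y\omega_h^d .
\]
The Khovanskii-Teissier inequalities \cite[Proposition~5.2]{Dem} say that nef
$(1,1)$-classes $\eta_1,\dotsc,\eta_d$ on a compact K\"ahler manifold of dimension $d$
satisfy $\eta_1\dotsm\eta_d\geq\prod(\eta_i^d)^{1/d}$. By the binomial formula,
$P_H^{1/d}$ is therefore superadditive. It is also homogeneous of degree one, which
proves (ii).

Finally, suppose that zero lies in the closure of the orbit of $H$. Then it lies in
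the closure of the orbit of the linear map $r$. By the Hilbert-Mumford criterion
\cite[Theorem~2.1]{MFK}, there are a basis $\alpha_1,\dotsc,\alpha_g$ of $V$ and
integers $w_1\leq\dotsb\leq w_g$ with sum zero, such that
\begin{equation}\label{eq:HM}
  r(\alpha_I)=0\qquad\text{whenever $|I|=d$ and $\sum_{i\in I}w_i\leq0$.}
\end{equation}
Let $U_k\subseteq\Lie A$ be the common kernel of $\alpha_1,\dotsc,\alpha_k$. At a
general point $x\in X$, these $k$ forms span a subspace of $T_x^{\ast}X$ of dimension
$s_k=d-\rho_X(U_k)$. Since $\dim U_k=g-k$, Lemma~\ref{lem:subspaces} gives
$s_k\geq dk/g$. Let $I$ be the set of those $k$ for which $s_k>s_{k-1}$. The
$\alpha_k$ with $k\in I$ form a basis of $T_x^{\ast}X$, so $r(\alpha_I)\neq0$.
Summation by parts shows that
\[
  \sum_{k\in I}w_k=dw_g-\sum_{k=1}^{g-1}(w_{k+1}-w_k)s_k
  \leq dw_g-\frac dg\sum_{k=1}^{g-1}k(w_{k+1}-w_k)=\frac dg\sum_{k=1}^gw_k=0.
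\]
This contradicts \eqref{eq:HM}.
\end{proof}

The general case follows by working through a slope filtration.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use the notation of Definition~\ref{def:slope}, and set $p=\Pi=1$ for a point. By
induction on $n$, it suffices to show that
\[
  p(X)\geq\mu_1^{d_1}\,p(X_1).
\]
Let $f\colon X\to X_1$ be the projection. Choose a very general point $x\in X$ such
that $X_1$ is smooth at $f(x)$ and $f$ is smooth at $x$. Let $F$ be the irreducible
component through $x$ of the fiber of $f$. After a translation, $F$ is a subvariety of
$B_1$ of dimension $d_1$. For every abelian subvariety $B\subseteq B_1$, we have
\[
  \rho_F(B)\leq\dim(T_xF\cap\Lie B)=\dim(T_xX\cap\Lie B)=\rho_X(B).
\]
Thus the slope of $F$ in $B_1$ is at least $\mu_1=(\dim B_1)/d_1$, and hence equal to
it. Proposition~\ref{prop:semistable} gives $p(F)\geq\mu_1^{d_1}$.

Choose $p(F)$ holomorphic $d_1$-forms $\beta_j$ on $A$ whose restrictions to $F$ are
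linearly independent. Choose also $p(X_1)$ holomorphic $(d-d_1)$-forms $\eta_i$ on
$A/B_1$ whose restrictions to $X_1$ are linearly independent. We claim that the
$d$-forms $f^{\ast}\eta_i\wedge\beta_j$ are linearly independent on $X$.

In suitable coordinates $(y,z)$ centered at $x$, the map $f$ is the projection to $y$.
Write $\eta_i=a_i(y)\,dy$, and write the restriction of $\beta_j$ to the fibers as
$b_j(y,z)\,dz$, where $dy$ and $dz$ are the coordinate volume forms. A linear relation
among our $d$-forms then reads
\[
  \sum_j\Bigl(\sum_ic_{ij}a_i(y)\Bigr)b_j(y,z)=0 .
\]
The functions $b_j(0,z)$ are linearly independent, and this remains true of
$b_j(y,z)$ for each fixed $y$ near $0$. Hence $\sum_ic_{ij}a_i=0$ for every $j$, and
so all $c_{ij}$ are zero. This proves that $p(X)\geq p(F)\,p(X_1)$.
\end{proof}

\section{The rank of Fourier-Mukai transforms}

\subsection{Proofs for holonomic modules and perverse sheaves}
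\label{subsec:proofs}

We can now deduce the results of \S\ref{subsec:results-c} and
\S\ref{subsec:results-h}. Together, Theorems~\ref{thm:upper} and \ref{thm:lower} show
that
\begin{equation}\label{eq:Gauss}
  \delta(X)\geq\binom{2d}{d}^{-1}\Pi(X)
\end{equation}
for every irreducible subvariety $X\subseteq A$ of dimension $d\geq1$ with finite
stabilizer.

\begin{proof}[Proof of Theorem~\ref{thm:h-main}]
All terms in \eqref{eq:FK} are nonnegative. Apply \eqref{eq:Gauss} to those for which
$X$ has positive dimension and finite stabilizer, and discard the others.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
If the stabilizer of $X$ is infinite, let $B$ be its identity component; then
$\rho_X(B)=\dim B$. Otherwise, let $B$ achieve the slope of $X$. From
Theorem~\ref{thm:h-main}, \eqref{eq:Pi-mu} and $\binom{2d}{d}<4^d$, we get
$\mu(X)^d\leq4^d\chi(A,\Mmod)$.
\end{proof}

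\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Suppose that $1\leq d\leq g/8$. A proper subvariety of a simple abelian variety has
finite stabilizer, so $\chi(A,\Mmod)>(g/4d)^d\geq2^d$. This proves (a). The function
$t\mapsto t\log(g/4t)$ is concave, so for $2\leq d\leq g/8$ we have
\[
  \chi(A,\Mmod)>\min\bigl((g/8)^2,\,2^{g/8}\bigr).
\]
The right-hand side equals $g^2/64$ when $g\geq32$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:c-simple} and \ref{thm:c-general}]
By \S\ref{subsec:index}, we have $\chi(A,E)\geq r\,\delta(X)$. Now apply
\eqref{eq:Gauss}. When $A$ is simple and $0<d<g$, the stabilizer of $X$ is finite and
$\Pi(X)=(g/d)^d$.
\end{proof}

\subsection{Examples}
\label{subsec:examples}

The two examples below show that the bounds have the right shape.

\begin{example}
Let $C$ be a curve of genus $g$ whose Jacobian $A$ is simple, and let $0<d<g$. The
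Abel-Jacobi map $C^{(d)}\to A$ is birational onto its image, and semismall by Martens'
theorem. The direct image $E$ of $\CC[d]$ is therefore a perverse sheaf of rank one
along a support of dimension $d$. By Macdonald's formula,
\[
  \chi(A,E)=\binom{2g-2}{d}\leq\Bigl(\frac{2eg}{d}\Bigr)^d.
\]
Consider all perverse sheaves with $d$-dimensional support on simple abelian varieties
of dimension $g$. By Theorem~\ref{thm:c-simple}, the $d$-th root of their least Euler
characteristic lies between $g/4d$ and $2eg/d$.
\end{example}

\begin{example}
Let $C_1,\dotsc,C_d$ be curves of genera $2\leq g_1\leq\dotsb\leq g_d$, whose Jacobians
$J_i$ are simple and pairwise non-isogenous. Let $X=\prod C_i$ inside $A=\prod J_i$.
Every abelian subvariety of $A$ is a product of some of the $J_i$. Thus
$B_i=J_1\times\dotsb\times J_i$ is a slope filtration, with $\mu_i=g_i$, and
\[
  p(X)=\Pi(X)=g_1\dotsm g_d,\qquad
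  \chi\bigl(A,\CC_X[d]\bigr)=\prod_{i=1}^d(2g_i-2)<2^d\,\Pi(X).
\]
So equality holds in Theorem~\ref{thm:lower}, and Theorems~\ref{thm:c-general} and
\ref{thm:h-main} are within a factor of $8^d$ of the true value.
\end{example}

\end{document}
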